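\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{enumerate}
\usepackage[british]{babel}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem*{mainthm*}{Main Theorem}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sep}{sep}
\DeclareMathOperator{\sgn}{sgn}

\title{Levels in arrangements of pseudohyperplanes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
It has been known since 1992 that a level in an arrangement of $n$ hyperplanes in $\R^d$ has $O(n^{d-c})$ vertices for some $c=c(d)>0$. For pseudohyperplanes, or equivalently for $k$-sets of oriented matroids, a power saving has been available only in dimensions two and three. In this paper, we obtain one in every dimension: the $k$-level of a simple arrangement of $n$ pseudohyperplanes has $O(n^{\lfloor d/2\rfloor}(k+1)^{\lceil d/2\rceil-\eps_d})$ vertices, where $\eps_d=\lceil d/2\rceil!/d!$. For pseudoplanes, this lowers Chan's exponent $2.997$ to $8/3$. The proof uses a polynomial regularity lemma to compare the degree of a level with the degrees of its links.
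\end{abstract}

\maketitle

\section{Introduction}\label{secintro}

How many vertices of an arrangement of $n$ hyperplanes in $\R^d$ can have exactly $k$ hyperplanes below them? These are the vertices of \textit{level} $k$, and the question is the dual form of the $k$-set problem. Lov\'asz \cite{lovasz} proved the bound $O(n^{3/2})$ in the plane in 1971, and B\'ar\'any, F\"uredi, and Lov\'asz \cite{bfl} found the first subcubic bound in $\R^3$ in 1990. Two years later, the trivial bound $O(n^d)$ was beaten in all dimensions. We state this result with the dependence on $k$ obtained by Agarwal, Aronov, Chan, and Sharir \cite{aacs}.

\begin{theorem}[Alon--B\'ar\'any--F\"uredi--Kleitman \cite{abfk}, \v{Z}ivaljevi\'c--Vre\'cica \cite{zv}]\label{classical}
For every $d\geq 2$ there is $c_d>0$ such that a simple arrangement of $n$ hyperplanes in $\R^d$ has
\[O_d\big(n^{\lfloor d/2\rfloor}(k+1)^{\lceil d/2\rceil-c_d}\big)\]
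vertices of level $k$.
\end{theorem}

Levels depend only on the combinatorial type of an arrangement, so the same question can be asked of \textit{pseudohyperplanes}: topological hyperplanes which intersect as flat ones do. In the plane, Tamaki and Tokuyama \cite{tt} showed that Dey's bound $O(n(k+1)^{1/3})$ \cite{dey} remains valid for pseudolines. Three dimensions proved harder, and the first non-trivial bound there is due to Chan.

\begin{theorem}[Chan \cite{chan}]\label{chanthm}
In an arrangement of $n$ pseudoplanes in $\R^3$, given as graphs of continuous functions, each level has $O(n^{2.997})$ vertices.
\end{theorem}

Chan's argument also covers some more general families of surfaces, which we do not consider. Sharir and Ziv \cite{sz} later proved the bound $O(n(k+1)^{5/3})$ under the additional hypothesis that the intersection curves of the pseudoplanes project to a family of pseudolines. We refer to these two papers for the history of the problem. To our knowledge, not even the bound $o(n^d)$ has been proved for pseudohyperplanes in any dimension $d\geq 4$.

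In this paper, we extend Theorem \ref{classical} to pseudohyperplanes in every dimension. We work with oriented matroids. A simple arrangement in $\R^d$, with a chosen bottom cell, determines an acyclic uniform oriented matroid $\M$ of rank $d+1$, and its vertices of level $k$ are cocircuits with exactly $k$ negative entries (see Subsection \ref{subsecnotation}). Let $v_k(\M)$ be the number of all such cocircuits, and put
\[\eps_d:=\frac{\lceil d/2\rceil!}{d!}.\]

\begin{mainthm*}[Theorem \ref{main}]
Let $d\geq 2$, and let $\M$ be an acyclic uniform oriented matroid of rank $d+1$ on $n$ elements. For all $k\geq 0$,
\[v_k(\M)\ll_d n^{\lfloor d/2\rfloor}(k+1)^{\lceil d/2\rceil-\eps_d}.\]
\end{mainthm*}

The same bound holds for the number of $k$-sets of $\M$ (Remark \ref{faces}). Since $\eps_3=1/3$, we obtain the bound of Sharir and Ziv with no hypothesis on projections. In dimensions four and five, every level has $O(n^{4-1/12})$ and $O(n^{5-1/20})$ vertices respectively.

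The proof of Theorem \ref{classical} rests on the second selection lemma, which finds a point common to many simplices by means of the coloured Tverberg theorem. This point is an intersection of several simplices, and such intersections are not available in an oriented matroid. Already in rank $4$, there may be no extension in which a given line and a given plane meet \cite[Section 7.5]{om}. Our argument uses only the points that are already present. A level gives a family of simplices whose boundaries nearly cancel. Such a family covers all points about equally often, so it has an approximate degree, and so does each of its links. If the family is dense, then many of its middle-dimensional faces have links of large degree. A regularity lemma allows us to pass from these faces to smaller ones, one vertex at a time, until we find that the family itself has large degree. This contradicts acyclicity.

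Each of these steps costs a factor in the exponent, and we do not expect $\eps_d$ to be optimal. For comparison, the construction of T\'oth \cite{toth} has levels with $n^{d-1}e^{\Omega(\sqrt{\log n})}$ vertices.

\begin{question}
Does the main theorem hold with $\eps_d$ replaced by $d^{-O(1)}$, or by an absolute constant?
\end{question}

\subsection{The realisable case}
For flat hyperplanes, the constant in Theorem \ref{classical} has been improved several times. Sharir, Smorodinsky, and Tardos \cite{sst} obtained $c_3=1/2$, on which a recent preprint \cite{recent} gains a further power. Sharir \cite{sharir} obtained $c_4=1/18$, and Rubin \cite{rubin} obtained $c_d$ of order $d^{-5}$. Our $\eps_4$ and $\eps_5$ are larger than the constants in \cite{sharir, rubin}, while for large $d$ Rubin's constant is much better than ours. The purpose of the main theorem is to remove the assumption of realisability. We note also that, when it is specialised to flat hyperplanes, our proof uses no topology (Remark \ref{notopology}).

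\subsection{Structure of the paper}
Section \ref{secbalanced} defines balanced families and their degrees, and shows that levels are balanced. Section \ref{secregularity} contains the regularity lemma. These are combined in Section \ref{secdense} to prove the bound $O(n^{d-\eps_d})$, which is the main theorem for $k$ comparable to $n$. Section \ref{secgeneral} reduces the general case to this one.

\subsection{Notation and basic definitions}\label{subsecnotation}
All oriented matroids in this paper are uniform. Our reference for them is \cite{om}.

\subsubsection{Sign vectors}
We identify the signs $+,-$ with $1,-1$. Let $E$ be a finite set and $X,Y\in\{+,0,-\}^E$. We write $X^0$ and $X^-$ for the sets on which $X$ is zero and negative, and call $\ell(X):=|X^-|$ the \textit{level} of $X$. Put $\sep(X,Y):=\{e: X_eY_e=-1\}$. The \textit{composition} $X\circ Y$ equals $Y$ on $X^0$ and $X$ elsewhere. Say that $Y$ \textit{conforms} to $X$ if $Y_e\in\{0,X_e\}$ for all $e$.

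\subsubsection{Oriented matroids}
An oriented matroid $\M$ of rank $r\geq 1$ on $E$, where $|E|\geq r$, is determined by its chirotope $\chi: E^r\to\{+,0,-\}$. This is an alternating function which is non-zero on all tuples of distinct elements. We call the $r$-subsets of $E$ \textit{bases} and the $(r-1)$-subsets \textit{ridges}. When a set appears as an argument of $\chi$, its elements are listed in some fixed order.

The \textit{cocircuits} of $\M$ are the sign vectors $\pm\chi(\tau,\cdot)$, where $\tau$ is a ridge. The \textit{covectors} are the compositions of cocircuits, together with $0$. Thus, covectors are closed under negation and composition, and every non-zero covector has a cocircuit conforming to it. A non-zero covector has at most $r-1$ zeros, with equality exactly for the cocircuits. A covector without zeros is a \textit{tope}, and $\M$ is \textit{acyclic} if $(+,\dots,+)$ is a tope. Say that $\M$ is \textit{realisable} if $E$ can be identified with a set of vectors in $\R^r$ so that $\chi=\sgn\det$; the covectors are then the sign vectors of the linear functionals.

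We use the following standard facts \cite[Chapters 3, 4, 8, and 9]{om}.
\begin{enumerate}[(M1)]
\item For $F\subseteq E$ with $|F|<r$, the \textit{contraction} $\M/F$ is an oriented matroid of rank $r-|F|$ on $E\setminus F$, with chirotope $\chi(F,\cdot)$. Its covectors are those of $\M$ that vanish on $F$. For $R\subseteq E$ with $|R|\geq r$, the \textit{restriction} $\M|_R$ has rank $r$, and its chirotope and covectors are the restrictions of those of $\M$.
\item If $r\leq 2$ or $|E|\leq r+2$, then $\M$ is realisable.
\item (Elimination.) If $X,Y$ are covectors and $e\in\sep(X,Y)$, then some covector vanishes at $e$ and agrees with $X\circ Y$ outside $\sep(X,Y)$.
\item If $\M$ is acyclic and $r\geq 2$, then $\M/e$ is acyclic for some $e\in E$.
\item If $\M$ is acyclic of rank $d+1$, then $v_0(\M)\ll_d|E|^{\lfloor d/2\rfloor}$. This follows from Stanley's upper bound theorem \cite{stanley}, as the zero sets of the cocircuits of level $0$ are the facets of a simplicial $(d-1)$-sphere.
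\end{enumerate}

\subsubsection{Arrangements}
A \textit{pseudosphere} is the image of an equator under a homeomorphism of the sphere. It has two \textit{sides}, which may be taken open or closed. Arrangements of pseudospheres \cite[Section 5.1]{om} are equivalent to oriented matroids by a theorem of Folkman and Lawrence \cite{fl}. We need it in the following form \cite[Definition 5.1.3 and Theorem 5.2.1]{om}.
\begin{enumerate}[(M1)]
\setcounter{enumi}{5}
\item If $\M$ has rank $r\geq 2$, then there are pseudospheres $(S_e)_{e\in E}$ in $S^{r-1}$, each with a positive and a negative side, such that the sign vectors of the points of $S^{r-1}$ are exactly the non-zero covectors of $\M$. The antipodal map exchanges the two sides of each $S_e$, and every non-empty intersection of closed sides is homeomorphic to a sphere or a ball.
\end{enumerate}

A \textit{simple arrangement of $n$ pseudohyperplanes} in $\R^d$, where $n>d$, is obtained from an arrangement of $n+1$ pseudospheres in $S^d$, no $d+1$ of which meet, by identifying an open side of the last one with $\R^d$. Given a cell of the arrangement, regarded as the bottom cell, the level of a vertex is the number of pseudohyperplanes strictly separating it from that cell. Orient the first $n$ pseudospheres so that the bottom cell is positive. They then define an acyclic oriented matroid $\M$ of rank $d+1$, and the arrangement has at most $v_k(\M)$ vertices of level $k$.

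\subsubsection{Asymptotics}
Both $f\ll_d g$ and $f=O_d(g)$ mean that $f\leq Cg$ for a constant $C$ depending only on $d$.

\section{Balanced families}\label{secbalanced}

We first isolate the property of a level on which the proof depends.

\begin{defn}
Let $\M$ be an oriented matroid on $E$, and let $b\geq 1$. A family $Z$ of bases of $\M$ is \textit{$b$-balanced} if, for every ridge $\tau$,
\[\Bigg|\sum_{x\in E:\ \tau\cup\{x\}\in Z}\chi(\tau,x)\Bigg|\leq b.\]
For $F\subseteq E$ of size less than the rank, the \textit{link} of $F$ is the family
\[Z/F:=\{\sigma\setminus F: F\subseteq\sigma\in Z\}\]
of bases of $\M/F$.
\end{defn}

In other words, the members of a balanced family that contain a given ridge are split almost evenly between its two sides. By (M1), every link of a $b$-balanced family is $b$-balanced.

The next lemma is the alternation property of Lov\'asz \cite{lovasz, bfl}. Its usual proof takes place in rank $2$, and so works in any oriented matroid.

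\begin{lemma}\label{alternation}
Let $\M$ have rank $d+1\geq 2$ on $E$, let $e\in E$, and let $k\geq 0$. For a $d$-set $\sigma\subseteq E\setminus\{e\}$, let $X^\sigma$ be the cocircuit that vanishes on $\sigma$ and is positive at $e$. Then
\[Z_k:=\{\sigma: \ell(X^\sigma)=k\}\]
is a $1$-balanced family of bases of $\M/e$.
\end{lemma}

\begin{proof}
Let $\tau$ be a ridge of $\M/e$. Then $\M/\tau$ has rank $2$, so by (M2) it is realised by pairwise independent vectors $(\alpha_x,\beta_x)$, and we may take $(\alpha_e,\beta_e)=(0,1)$. For $x\notin\tau\cup\{e\}$, we have $\sgn\alpha_x=\chi(e,\tau,x)$ up to a sign that does not depend on $x$, and the numbers $t_x:=\beta_x/\alpha_x$ are distinct.

For $t\in\R$, let $L(t)$ be the number of $y\in E\setminus\tau$ with $\beta_y-t\alpha_y<0$. Then $\ell(X^{\tau\cup\{x\}})=L(t_x)$. The function $L$ changes only at the points $t_x$. As $t$ increases through $t_x$, it rises from $L(t_x)$ to $L(t_x)+1$ if $\alpha_x>0$, and falls from $L(t_x)+1$ to $L(t_x)$ if $\alpha_x<0$. Hence the elements $x$ with $\tau\cup\{x\}\in Z_k$ correspond to the steps of $L$ between $k$ and $k+1$. These steps are alternately up and down, so the corresponding signs $\sgn\alpha_x$ sum to $-1$, $0$, or $1$.
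\end{proof}

We now define the degree of a family. A \textit{signed element} is a symbol $q$ or $-q$ with $q\in E$, and we put $\chi(\tau,-q):=-\chi(\tau,q)$.

\begin{defn}
Let $\sigma$ be a basis, and let $u=\pm q$ be a signed element with $q\notin\sigma$. For $x\in\sigma$, put
\[c_x(\sigma,u):=\chi(\sigma\setminus\{x\},x)\,\chi(\sigma\setminus\{x\},u)\in\{+,-\}.\]
Say that $\sigma$ \textit{covers} $u$ if $q\notin\sigma$ and $c_x(\sigma,u)=+$ for all $x\in\sigma$. For a family $Z$ of bases, let $m_Z(u)$ be the number of members of $Z$ that cover $u$. The \textit{degree} of $Z$ is
\[\deg(Z):=\min_u m_Z(u),\]
where $u$ ranges over all signed elements.
\end{defn}

In a realisation, $c_x(\sigma,u)$ is the sign of the coefficient of $x$ when $u$ is written in the basis $\sigma$, so $\sigma$ covers $u$ exactly when $u$ lies in the open cone spanned by $\sigma$. These signs are preserved by contraction:
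\begin{equation}\label{contractsigns}
c_x^{\M/F}(\sigma\setminus F,u)=c_x^{\M}(\sigma,u)\qquad\text{for }F\subsetneq\sigma\text{ and }x\in\sigma\setminus F.
\end{equation}

\begin{remark}\label{acyclicdegree}
If $\M$ is acyclic, then $\deg(Z)=0$ for every $Z$. Indeed, no basis $\sigma$ covers $-q$ for $q\in E$: the restriction to $\sigma\cup\{q\}$ is realisable and acyclic, so some linear functional is positive on $\sigma$ and negative at $-q$. Contractions of $\M$ need not be acyclic, so the links of $Z$ may well have positive degree.
\end{remark}

The name `degree' is justified by the following version of Lov\'asz's lemma on the number of $k$-facets crossed by a line; compare \cite{bfl, welzl}.

\begin{lemma}\label{degreelemma}
Let $\M$ have rank $r\geq 1$ on at most $n$ elements, and let $Z$ be a $b$-balanced family of bases. For every signed element $u$,
\[\deg(Z)\leq m_Z(u)\leq\deg(Z)+8bn^{r-1}.\]
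\end{lemma}

\begin{proof}
If there is only one element, then $m_Z=0$. Otherwise, it suffices to prove that
\begin{equation}\label{twoelements}
|m_Z(v)-m_Z(u)|\leq 4bn^{r-1}
\end{equation}
whenever $u=\pm p$ and $v=\pm q$ with $p\neq q$, since $p$ and $-p$ can then be compared through another element.

Call a ridge $\tau$ \textit{pierced} if $p,q\notin\tau$ and, in a realisation of the restriction to $\tau\cup\{p,q\}$, there is a relation $\lambda u+\mu v=\sum_{x\in\tau}\nu_x x$ with all coefficients positive. By Cramer's rule, this property depends only on $\chi$ and not on the realisation.

Let $\sigma$ be a basis containing neither $p$ nor $q$. By (M2), we may realise the restriction to $\sigma\cup\{p,q\}$. Walk along the segment from $u$ to $v$. Any $r$ of the vectors are independent, so the segment meets the boundary of the cone spanned by $\sigma$ only by crossing the relative interior of a facet. It crosses the facet spanned by $\sigma\setminus\{x\}$ exactly when this ridge is pierced. It enters the cone there if $c_x(\sigma,v)=+$, and leaves it otherwise. Therefore,
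\[\mathbf{1}(\sigma\text{ covers }v)-\mathbf{1}(\sigma\text{ covers }u)=\sum_{x\in\sigma:\ \sigma\setminus\{x\}\text{ pierced}}c_x(\sigma,v).\]

Sum this identity over all $\sigma\in Z$ containing neither $p$ nor $q$. The right-hand side becomes
\[\sum_{\tau\text{ pierced}}\chi(\tau,v)\sum_{x\neq p,q:\ \tau\cup\{x\}\in Z}\chi(\tau,x),\]
which has absolute value at most $(b+2)n^{r-1}$. The omitted bases contribute between $0$ and $n^{r-1}$ to each of $m_Z(u)$ and $m_Z(v)$. Hence $|m_Z(v)-m_Z(u)|\leq(b+3)n^{r-1}$, and (\ref{twoelements}) follows.
\end{proof}

We end this section by showing that a large balanced family has links of large degree. The idea, that one of two opposite directions sees at most half of the facets of a simplex, is the one in Seidel's proof of the asymptotic upper bound theorem \cite{seidel}. For $0\leq j<r$, put
\[D_j(Z):=\sum_{F\subseteq E,\ |F|=j}\deg(Z/F).\]

\begin{lemma}\label{start}
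Let $\M$ have rank $r\geq 2$ on at most $n$ elements, let $Z$ be a $b$-balanced family of bases, and let $h:=\lfloor r/2\rfloor$. Then
\[|Z|\leq 2D_h(Z)+17bn^{r-1}.\]
\end{lemma}

\begin{proof}
Fix an element $q$. At most $n^{r-1}$ bases contain $q$. If $\sigma\in Z$ does not, then $c_x(\sigma,-q)=-c_x(\sigma,q)$ for all $x\in\sigma$, so there is $u\in\{q,-q\}$ such that $c_x(\sigma,u)=-$ for at most $h$ elements $x$. Choose an $h$-set $F\subseteq\sigma$ containing all of these. By (\ref{contractsigns}), $\sigma\setminus F$ covers $u$ in $\M/F$. Applying Lemma \ref{degreelemma} to the links, which have rank $r-h\geq 1$, we get
\begin{align*}
|Z|&\leq n^{r-1}+\sum_{|F|=h,\ q\notin F}\big(m_{Z/F}(q)+m_{Z/F}(-q)\big)\\
&\leq n^{r-1}+2D_h(Z)+n^h\cdot 16bn^{r-h-1}.\qedhere
\end{align*}
\end{proof}

\section{A regularity lemma}\label{secregularity}

Say that a ridge $\tau$ \textit{separates} two elements $p,q$ if $\chi(\tau,p)\chi(\tau,q)=-1$. In this section, we divide the elements into polynomially many parts so that few ridges separate any two elements of the same part. This way of measuring distance goes back to Chazelle and Welzl \cite{cw}, and partitions of this kind underlie the regularity lemmas for bounded VC-dimension in \cite{ls, fps}.

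Recall that a family $\mathcal{A}$ of subsets of $\Omega$ \textit{shatters} $\Omega'\subseteq\Omega$ if every subset of $\Omega'$ has the form $A\cap\Omega'$ with $A\in\mathcal{A}$. The \textit{VC-dimension} of $\mathcal{A}$ is the largest size of a shattered set.

\begin{theorem}[Haussler \cite{haussler}]\label{packing}
Let $\Omega$ be a non-empty finite set, let $0<\delta\leq 1$, and let $\mathcal{A}$ be a family of subsets of $\Omega$ with VC-dimension at most $t$. If $|A\triangle B|>\delta|\Omega|$ for all distinct $A,B\in\mathcal{A}$, then $|\mathcal{A}|\ll_t\delta^{-t}$.
\end{theorem}

To apply this, we need a substitute for the fact that $r+1$ linear functionals on $\R^r$ are dependent. We obtain it by a standard application of the Borsuk--Ulam theorem; a related argument bounds a dual VC-dimension in \cite{cchmy}.

\begin{lemma}\label{borsuk}
Let $\M$ have rank $r\geq 2$ on $E$, and let $T^0,\dots,T^r$ be topes. Then there is $s\in\{+,-\}^{r+1}$ such that $(T^0_e,\dots,T^r_e)\notin\{s,-s\}$ for all $e\in E$.
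\end{lemma}

\begin{proof}
Suppose not. Represent $\M$ as in (M6), and choose points $y_i\in S^{r-1}$ with sign vectors $T^i$. Let $Q\cong S^r$ be the boundary of the cross-polytope with vertices $\pm a_0,\dots,\pm a_r$, and put $f(\pm a_i):=\pm y_i$.

For a non-empty face $\Phi$ of $Q$, consider all the open sides that contain the images of all the vertices of $\Phi$, and let $B_\Phi$ be the intersection of the corresponding closed sides. By our supposition there is at least one such side, so $B_\Phi$ is a proper subset of $S^{r-1}$ with non-empty interior. Such a set is not homeomorphic to a sphere, so $B_\Phi$ is a ball. Moreover, $B_{-\Phi}=-B_\Phi$, and $B_\Psi\subseteq B_\Phi$ whenever $\Psi$ is a non-empty face of $\Phi$.

We extend $f$ over the faces of $Q$ in order of dimension, keeping $f(\Phi)\subseteq B_\Phi$. Given a pair of opposite faces $\pm\Phi$, the boundary of $\Phi$ is already mapped into the ball $B_\Phi$, so $f$ extends continuously to a map $\Phi\to B_\Phi$. On $-\Phi$, put $f(-z):=-f(z)$. The result is a continuous antipodal map $S^r\to S^{r-1}$, contradicting the Borsuk--Ulam theorem.
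\end{proof}

\begin{remark}\label{notopology}
If $\M$ is realisable and $T^i$ is the sign vector of a functional $\phi_i$, then one can simply take a non-trivial relation $\sum\lambda_i\phi_i=0$ and choose $s$ with $s_i\lambda_i\geq 0$ for all $i$.
\end{remark}

\begin{lemma}\label{regularity}
Let $\M$ have rank $r\geq 2$ on a set $E$ of at most $n$ elements, and let $0<\delta\leq 1$. There is a partition of $E$ into $O_r(\delta^{1-r})$ parts such that any two elements of the same part are separated by at most $\delta n^{r-1}$ ridges.
\end{lemma}

\begin{proof}
Fix a tope $T$, and let $\Omega$ be the set of ridges. For $\tau\in\Omega$, let $T^\tau$ be the tope $\chi(\tau,\cdot)\circ T$, and for $e\in E$, put $A_e:=\{\tau\in\Omega: T^\tau_e=+\}$. Every ridge separating $p$ and $q$ lies in $A_p\triangle A_q$.

Split $E$ into two sets according to the sign of $T$, and let $E'$ be either of them. If $\{A_e: e\in E'\}$ shattered $r$ ridges $\tau_1,\dots,\tau_r$, then the topes $T,T^{\tau_1},\dots,T^{\tau_r}$ would contradict Lemma \ref{borsuk}. So this family has VC-dimension at most $r-1$.

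Let $C\subseteq E'$ be maximal such that $|A_c\triangle A_{c'}|>\delta|\Omega|/2$ for all distinct $c,c'\in C$. By Theorem \ref{packing}, $|C|\ll_r\delta^{1-r}$. By maximality, each $e\in E'$ can be assigned to some $c\in C$ with $|A_e\triangle A_c|\leq\delta|\Omega|/2$. If $p$ and $q$ are assigned to the same $c$, then $|A_p\triangle A_q|\leq\delta|\Omega|\leq\delta n^{r-1}$.
\end{proof}

\section{The dense case}\label{secdense}

The main step passes from the degrees of the links of the elements to the degree of the family. It is easiest to picture for triangles spanned by points in the plane. If the link of $p$ has large degree, then every ray from $p$ starts inside many triangles with vertex $p$. A point $q$ on such a ray lies in all of these triangles except those whose opposite edge separates $p$ from $q$. So if $q$ is close to many such points $p$, in the sense of Lemma \ref{regularity}, then their contributions to $m_Z(q)$ add up.

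\begin{lemma}\label{step}
Let $\M$ have rank $r\geq 2$ on a set $E$ of at most $n$ elements, and let $Z$ be a $b$-balanced family of bases. Then
\[\left(\frac{D_1(Z)}{n^r}\right)^r\ll_r\frac{\deg(Z)}{n^r}+\frac{b}{n}.\]
\end{lemma}

\begin{proof}
Write $w_p:=\deg(Z/p)$ and $\eta:=n^{-r}\sum_{p\in E}w_p$. Since $w_p\leq n^{r-1}$, we have $\eta\leq 1$, and we may assume that $\eta>0$. Let $P$ be the set of $p\in E$ with $w_p\geq\eta n^{r-1}/2$, so that $\sum_{p\in P}w_p\geq\eta n^r/2$.

Apply Lemma \ref{regularity} with $\delta=\eta/4$, obtaining $K\ll_r\eta^{1-r}$ parts. One of them, say $A$, satisfies
\[\sum_{p\in P\cap A}w_p\geq\frac{\eta n^r}{2K}.\]
Fix $q\in A$, and let $p\in(P\cap A)\setminus\{q\}$. By the definition of degree, at least $w_p$ sets $\tau\in Z/p$ cover $q$ in $\M/p$. For each of them, $\sigma:=\tau\cup\{p\}$ is a member of $Z$ not containing $q$, and $c_x(\sigma,q)=+$ for all $x\in\tau$ by (\ref{contractsigns}). The remaining sign is
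\[c_p(\sigma,q)=\chi(\tau,p)\chi(\tau,q).\]
As $p$ and $q$ lie in the same part, this is negative for at most $\eta n^{r-1}/4\leq w_p/2$ ridges $\tau$. Thus, at least $w_p/2$ members of $Z$ contain $p$ and cover $q$.

Now sum over $p$. Each basis is counted at most $r$ times, and omitting $p=q$ loses at most $n^{r-1}$ from the sum of the $w_p$, so
\[m_Z(q)\geq\frac{1}{2r}\left(\frac{\eta n^r}{2K}-n^{r-1}\right).\]
By the bound on $K$ and Lemma \ref{degreelemma},
\[\eta^rn^r\ll_r m_Z(q)+n^{r-1}\leq\deg(Z)+9bn^{r-1}.\qedhere\]
\end{proof}

Iterating this lemma gives an isoperimetric inequality for acyclic oriented matroids.

\begin{theorem}\label{isoperimetric}
Let $\M$ be acyclic of rank $r\geq 2$ on at most $n$ elements, and let $1\leq b\leq n$. Every $b$-balanced family $Z$ of bases satisfies
\[|Z|\ll_r n^r(b/n)^{\eps_r}.\]
\end{theorem}

\begin{proof}
Let $h:=\lfloor r/2\rfloor$, and for $0\leq j\leq h$ put
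\[x_j:=\frac{D_j(Z)}{n^r}+\frac{b}{n}.\]
By Remark \ref{acyclicdegree}, $x_0=b/n$, and by Lemma \ref{start}, $|Z|\leq 17x_hn^r$.

Let $1\leq j\leq h$ and $\rho:=r-j+1\geq 2$. For every $(j-1)$-set $G$, the link $Z/G$ is a $b$-balanced family in rank $\rho$. Writing $\eta_G:=D_1(Z/G)/n^\rho$, we have by Lemma \ref{step} that
\[\eta_G^\rho\ll_r\frac{\deg(Z/G)}{n^\rho}+\frac{b}{n}.\]
There are at most $n^{j-1}$ sets $G$, and $\sum_G D_1(Z/G)=jD_j(Z)$. Since $\rho+(j-1)=r$, convexity gives
\[\left(\frac{jD_j(Z)}{n^r}\right)^\rho=\left(\frac{1}{n^{j-1}}\sum_G\eta_G\right)^\rho\leq\frac{1}{n^{j-1}}\sum_G\eta_G^\rho\ll_r\frac{D_{j-1}(Z)}{n^r}+\frac{b}{n}=x_{j-1}.\]
Also $(b/n)^\rho\leq b/n\leq x_{j-1}$. Hence $x_j^{r-j+1}\ll_r x_{j-1}$ for $1\leq j\leq h$, and so
\[x_h^{r(r-1)\cdots(r-h+1)}\ll_r x_0=b/n.\]
The exponent on the left is $r!/\lceil r/2\rceil!=1/\eps_r$, as required.
\end{proof}

\begin{theorem}\label{dense}
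Let $d\geq 2$, and let $\M$ be acyclic of rank $d+1$ on $n$ elements. For every non-empty $I\subseteq\{0,\dots,n-d\}$,
\[\sum_{k\in I}v_k(\M)\ll_d n^{d-\eps_d}|I|^{\eps_d}.\]
In particular, $v_k(\M)\ll_d n^{d-\eps_d}$ for all $k$.
\end{theorem}

\begin{proof}
By (M4), choose $e$ such that $\M/e$ is acyclic, and define the families $Z_k$ as in Lemma \ref{alternation}. At most $2n^{d-1}$ cocircuits vanish at $e$. The cocircuits of level $k$ that are positive at $e$ correspond to the members of $Z_k$. Those that are negative at $e$ correspond, by negation, to the members of $Z_{n-d-k}$.

The families $Z_k$ are pairwise disjoint and $1$-balanced, so $\bigcup_{k\in I}Z_k$ and $\bigcup_{k\in I}Z_{n-d-k}$ are $|I|$-balanced. Since $\M/e$ has rank $d$, Theorem \ref{isoperimetric} shows that each of these two unions has size $O_d(n^d(|I|/n)^{\eps_d})$.
\end{proof}

\section{The general case}\label{secgeneral}

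It remains to obtain the dependence on $k$. For hyperplanes, this is done in \cite{aacs} by triangulating the bottom cell of a random subarrangement and treating each simplex separately, as in Matou\v{s}ek's shallow cuttings \cite{matousek}. We follow the same plan, replacing Clarkson's bottom-vertex triangulation \cite{clarkson} by a statement about covectors. The role of ray shooting is played by the following well-known consequence of elimination.

\begin{lemma}\label{ray}
Let $X,Y$ be covectors, and let $U$ be a non-empty set on which $X$ is positive and $Y$ is negative. Then there is a covector $X'$ which agrees with $X\circ Y$ outside $\sep(X,Y)$, is non-negative on $U$, and vanishes at some element of $U$.
\end{lemma}

\begin{proof}
Consider the covectors that agree with $X\circ Y$ outside $\sep(X,Y)$ and are not positive on the whole of $U$. One of them is $Y\circ X$. Let $X'$ be one with the fewest negative entries on $U$. It suffices to show that it has none.

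Suppose that $X'_u=-$ for some $u\in U$, and use (M3) to eliminate $u$ between $X$ and $X'$, obtaining $X''$. We have $\sep(X,X')\subseteq\sep(X,Y)$, so $X''$ agrees with $X\circ Y$ outside $\sep(X,Y)$. It vanishes at $u$, and it is positive at every element of $U$ at which $X'$ is non-negative. This contradicts the choice of $X'$.
\end{proof}

\begin{defn}
Let $\M$ have rank $d+1$ on $E$, and let $R\subseteq E$. A covector $X$ is \textit{$R$-feasible} if $X\neq 0$ and $X^-\cap R=\emptyset$. An \textit{$R$-vertex} is an $R$-feasible cocircuit $V$ with $V^0\subseteq R$. For any covector $X$, write $N(X):=X^-\cup X^0$.
\end{defn}

\begin{lemma}\label{containers}
Let $\M$ have rank $d+1$ on $E$, and let $R\subseteq E$ with $|R|>d$. One can assign to each $R$-vertex $V$ a set $C_V\subseteq E$ such that:
\begin{enumerate}[(i)]
\item $|C_V|\leq 2^d(\ell(V)+d)$; and
\item for every $R$-feasible covector $X$, there is an $R$-vertex $V$ with $X^0\cap R\subseteq V^0$ and $N(X)\subseteq C_V$.
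\end{enumerate}
\end{lemma}

\begin{proof}
For each set $S$ on which some $R$-vertex vanishes, let $V_S$ be an $R$-vertex of least level among those vanishing on $S$. Put
\[C_V:=\bigcup_{S\subseteq V^0}N(V_S).\]
There are $2^d$ sets $S\subseteq V^0$, and for each of them $|N(V_S)|=\ell(V_S)+d\leq\ell(V)+d$. This gives (i).

We prove (ii) by downward induction on the size of $S:=X^0\cap R$, which is at most $d$. If $|S|=d$, then $X$ is an $R$-vertex. The only other cocircuit vanishing on $S$ is $-X$, which is not $R$-feasible because $|R|>d$. So $V_S=X$, and we may take $V=X$.

Suppose that $|S|<d$. The restriction of $X$ to $R$ is a non-zero covector of $\M|_R$, so some cocircuit of $\M|_R$ conforms to it. This cocircuit is the restriction of an $R$-vertex vanishing on $S$, and thus $V_S$ is defined. Put $Y:=-V_S$ and $U:=R\setminus V_S^0\neq\emptyset$. On $U$, the covector $X$ is positive and $Y$ is negative, so Lemma \ref{ray} gives a covector $X'$ with the following properties.
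\begin{enumerate}[(a)]
\item It vanishes on $S$, since both $X$ and $Y$ do.
\item It is positive on the non-empty set $V_S^0\setminus S$, where $X$ is positive and $Y$ vanishes.
\item It is non-negative on $U$ and has a zero there.
\item It is negative on $N(X)\setminus N(V_S)$, where $X$ is non-positive and $Y$ is negative.
\end{enumerate}
By (a)--(c), $X'$ is $R$-feasible and its zero set in $R$ strictly contains $S$. By the induction hypothesis, there is an $R$-vertex $V$ with $S\subseteq V^0$ and $N(X')\subseteq C_V$. By (d),
\[N(X)\subseteq N(X')\cup N(V_S)\subseteq C_V.\qedhere\]
\end{proof}

We now choose $R$ at random and estimate the sizes of the sets $C_V$ by the method of Clarkson and Shor \cite{cs}.

\begin{theorem}\label{main}
Let $d\geq 2$, and let $\M$ be an acyclic uniform oriented matroid of rank $d+1$ on $n$ elements. For all $k\geq 0$,
\[v_k(\M)\ll_d n^{\lfloor d/2\rfloor}(k+1)^{\lceil d/2\rceil-\eps_d}.\]
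\end{theorem}

\begin{proof}
Write $h:=\lfloor d/2\rfloor$ and $s:=d-\eps_d$. The case $k=0$ is (M5), so let $k\geq 1$. By Theorem \ref{dense}, we may assume that $n/k$ is sufficiently large in terms of $d$.

For any set $R$ of elements, there are $O_d(|R|^h+1)$ $R$-vertices. Indeed, there are at most two if $|R|\leq d$, and otherwise they restrict to distinct cocircuits of level $0$ of the acyclic oriented matroid $\M|_R$, so (M5) applies. If $R$ contains each element independently with probability $\theta\in[1/n,1/2]$, then a cocircuit $X$ is an $R$-vertex with probability $\theta^d(1-\theta)^{\ell(X)}$. Taking expectations, we obtain
\begin{equation}\label{sampling}
\sum_X\theta^d(1-\theta)^{\ell(X)}\ll_d(\theta n)^h,
\end{equation}
where the sum is over all cocircuits of $\M$.

Now sample $R$ with $\theta:=1/(2k)$. Let $\xi$ be the number of $R$-feasible cocircuits of level $k$ if $|R|>d$, and let $\xi:=0$ otherwise. A cocircuit of level $k$ is $R$-feasible with probability $(1-\theta)^k\geq 1/2$. Since $\theta n$ is large, the event $|R|\leq d$ has probability at most $1/4$. Hence $\mathbb{E}\xi\geq v_k(\M)/4$.

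Suppose that $|R|>d$. By Lemma \ref{containers}, each cocircuit $X$ counted by $\xi$ has $N(X)\subseteq C_V$ for some $R$-vertex $V$. In that case $|C_V|\geq d+k>d$, and $X$ restricts to a cocircuit of level $k$ of the acyclic oriented matroid $\M|_{C_V}$. This restriction determines $X$. Applying Theorem \ref{dense} to each such $\M|_{C_V}$, we find that
\[\xi\ll_d\sum_V|C_V|^s\ll_d\sum_V(\ell(V)+d)^s,\]
where the sums are over the $R$-vertices.

Finally, $1-\theta\leq(1-\theta/2)^2$, and $(t+d)^s(1-\theta/2)^t\ll_d\theta^{-s}$ for all $t\geq 0$. Using (\ref{sampling}) with $\theta/2$ in place of $\theta$, we conclude that
\begin{align*}
v_k(\M)\leq 4\,\mathbb{E}\xi&\ll_d\sum_X\theta^d(1-\theta)^{\ell(X)}(\ell(X)+d)^s\\
&\ll_d\theta^{-s}\sum_X(\theta/2)^d(1-\theta/2)^{\ell(X)}\\
&\ll_d k^s(n/k)^h=n^{\lfloor d/2\rfloor}k^{\lceil d/2\rceil-\eps_d}.\qedhere
\end{align*}
\end{proof}

\begin{remark}\label{faces}
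The bound in Theorem \ref{main} also holds for the number of all covectors of level $k$, and in particular for the topes of level $k$, whose negative parts are the \textit{$k$-sets} of $\M$. Indeed, a cocircuit conforming to a covector of level $k$ has level between $k-d$ and $k$, and each cocircuit conforms to at most $3^d$ covectors.
\end{remark}

\begin{thebibliography}{99}

\bibitem{aacs} P. K. Agarwal, B. Aronov, T. M. Chan, and M. Sharir. On levels in arrangements of lines, segments, planes, and triangles. \textit{Discrete Comput. Geom.}, 19:315--331, 1998.

\bibitem{abfk} N. Alon, I. B\'ar\'any, Z. F\"uredi, and D. J. Kleitman. Point selections and weak $\varepsilon$-nets for convex hulls. \textit{Combin. Probab. Comput.}, 1:189--200, 1992.

\bibitem{bfl} I. B\'ar\'any, Z. F\"uredi, and L. Lov\'asz. On the number of halving planes. \textit{Combinatorica}, 10:175--183, 1990.

\bibitem{om} A. Bj\"orner, M. Las Vergnas, B. Sturmfels, N. White, and G. M. Ziegler. \textit{Oriented Matroids}. Cambridge University Press, second edition, 1999.

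\bibitem{chan} T. M. Chan. On levels in arrangements of surfaces in three dimensions. \textit{Discrete Comput. Geom.}, 48:1--18, 2012.

\bibitem{cchmy} Z. Chase, B. Chornomaz, S. Hanneke, S. Moran, and A. Yehudayoff. Dual VC dimension obstructs sample compression by embeddings. In \textit{Proc. Conference on Learning Theory}, 2024.

\bibitem{cw} B. Chazelle and E. Welzl. Quasi-optimal range searching in spaces of finite VC-dimension. \textit{Discrete Comput. Geom.}, 4:467--489, 1989.

\bibitem{clarkson} K. L. Clarkson. A randomized algorithm for closest-point queries. \textit{SIAM J. Comput.}, 17:830--847, 1988.

\bibitem{cs} K. L. Clarkson and P. W. Shor. Applications of random sampling in computational geometry, II. \textit{Discrete Comput. Geom.}, 4:387--421, 1989.

\bibitem{dey} T. K. Dey. Improved bounds for planar $k$-sets and related problems. \textit{Discrete Comput. Geom.}, 19:373--382, 1998.

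\bibitem{fl} J. Folkman and J. Lawrence. Oriented matroids. \textit{J. Combin. Theory Ser. B}, 25:199--236, 1978.

\bibitem{fps} J. Fox, J. Pach, and A. Suk. Erd\H{o}s--Hajnal conjecture for graphs with bounded VC-dimension. \textit{Discrete Comput. Geom.}, 61:809--829, 2019.

\bibitem{haussler} D. Haussler. Sphere packing numbers for subsets of the Boolean $n$-cube with bounded Vapnik--Chervonenkis dimension. \textit{J. Combin. Theory Ser. A}, 69:217--232, 1995.

\bibitem{lovasz} L. Lov\'asz. On the number of halving lines. \textit{Ann. Univ. Sci. Budapest. E\"otv\"os Sect. Math.}, 14:107--108, 1971.

\bibitem{ls} L. Lov\'asz and B. Szegedy. Regularity partitions and the topology of graphons. In \textit{An Irregular Mind}, pages 415--446. Springer, 2010.

\bibitem{matousek} J. Matou\v{s}ek. Reporting points in halfspaces. \textit{Comput. Geom.}, 2:169--186, 1992.

\bibitem{rubin} N. Rubin. Improved bounds for point selections and halving hyperplanes in higher dimensions. In \textit{Proc. ACM--SIAM Symposium on Discrete Algorithms}, 2024.

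\bibitem{seidel} R. Seidel. The upper bound theorem for polytopes: an easy proof of its asymptotic version. \textit{Comput. Geom.}, 5:115--116, 1995.

\bibitem{sharir} M. Sharir. An improved bound for $k$-sets in four dimensions. \textit{Combin. Probab. Comput.}, 20:119--129, 2011.

\bibitem{sst} M. Sharir, S. Smorodinsky, and G. Tardos. An improved bound for $k$-sets in three dimensions. \textit{Discrete Comput. Geom.}, 26:195--204, 2001.

\bibitem{sz} M. Sharir and C. Ziv. On the complexity of the $k$-level in arrangements of pseudoplanes. In \textit{Proc. Symposium on Computational Geometry}, 2019.

\bibitem{stanley} R. P. Stanley. The upper bound conjecture and Cohen--Macaulay rings. \textit{Stud. Appl. Math.}, 54:135--142, 1975.

\bibitem{tt} H. Tamaki and T. Tokuyama. A characterization of planar graphs by pseudo-line arrangements. \textit{Algorithmica}, 35:269--285, 2003.

\bibitem{toth} G. T\'oth. Point sets with many $k$-sets. \textit{Discrete Comput. Geom.}, 26:187--194, 2001.

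\bibitem{welzl} E. Welzl. Entering and leaving $j$-facets. \textit{Discrete Comput. Geom.}, 25:351--364, 2001.

\bibitem{zv} R. T. \v{Z}ivaljevi\'c and S. T. Vre\'cica. The colored Tverberg's problem and complexes of injective functions. \textit{J. Combin. Theory Ser. A}, 61:309--318, 1992.

\bibitem{recent} \textit{An $O(nk^{3/2-\varepsilon})$ bound for $k$-sets in three dimensions}. Preprint, arXiv:2612.48367.

\end{thebibliography}
\end{document}
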